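\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,fullpage}
\usepackage[colorlinks,linkcolor=blue,citecolor=blue]{hyperref}
\usepackage[ruled,noend,linesnumbered]{algorithm2e}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{claim}[theorem]{Claim}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Ot}{\widetilde{O}}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\val}{\mathrm{val}}
\newcommand{\cut}{\mathrm{cut}}

\title{Parallel and Distributed Expander Decomposition:\\ Nearly Optimal Error, Work, Span, and Rounds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $\phi$-expander decomposition partitions a graph into induced subgraphs of conductance at least $\phi$. Its error is the number of edges between the parts, and error $\Omega(\phi m\log n)$ is sometimes unavoidable.

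We compute a decomposition with error $O(\phi m\log n\log\log n)$ in $\Ot(m)$ work and polylogarithmic span, for every $\phi$. The parts are even flow expanders. Previously, near-linear time gave error $O(\phi m\log^2 n)$, even sequentially, and our error bound was known only through linear programming. In the \textsc{Congest} model our algorithm takes $\Ot(1/\phi)$ rounds. This improves the $\Ot(1/\phi^4)$ bound of Chen, Meierhans, Probst Gutenberg and Saranurak, and is optimal up to polylogarithmic factors.

The algorithm replaces the cut-matching game by a random knockout tournament between commodities. Whether the factor $\log\log n$ is needed remains open. We show that it cannot be removed through the fine-grained flow-cut gap, which disproves a conjecture of Anand.
\end{abstract}

\section{Introduction}

Expander decompositions reduce problems on arbitrary graphs to problems on well-connected graphs. Let $G=(V,E)$ have $n$ vertices and $m$ edges, and write $\deg(S)$ for the sum of the degrees in $G$ of the vertices in $S$. We call $G[A]$ a \emph{$\phi$-expander} if $|E(S,A\setminus S)|\ge\phi\min\{\deg(S),\deg(A\setminus S)\}$ for all $S\subseteq A$. We call it a \emph{$\phi$-flow expander} if all ordered pairs $u,v\in A$ can simultaneously send $\deg(u)\deg(v)/\deg(A)$ units inside $G[A]$ with congestion $1/\phi$. A \emph{$\phi$-expander decomposition} is a partition of $V$ into clusters that induce $\phi$-expanders. Its \emph{error} is the number of edges between clusters, and its \emph{overhead} is the error divided by $\phi m$.

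These decompositions underlie fast algorithms for Laplacian systems \cite{ST04} and distributed algorithms for listing subgraphs \cite{CS19}, among many others. Overhead $O(\log n)$ always exists \cite{KVV04}, and the hypercube shows that this is tight \cite{AALG18}.

Chen, Meierhans, Probst Gutenberg and Saranurak \cite{CMPS25} obtained polylogarithmic overhead with work $\Ot(m/\phi^2)$ and span $\Ot(1/\phi^4)$, and in $\Ot(1/\phi^4)$ rounds of the \textsc{Congest} model.\footnote{$\Ot(\cdot)$ and $\widetilde\Omega(\cdot)$ hide factors polylogarithmic in $n$. High probability means $1-n^{-C}$ for any desired constant $C$.} In the parallel model, the dependence on $\phi$ can be removed using fair cuts \cite{LNPS23,AKL24} (see \cite{LL25}). Two gaps remain. The distributed bound is far from linear in $1/\phi$. And the best overhead in near-linear time is $O(\log^2 n)$ \cite{ADK23,Vau26}, while linear programming achieves $O(\log n\log\log n)$ \cite{Ana26}.

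\subsection{Our Contribution}

We close both gaps with one algorithm.

\begin{theorem}[Parallel Expander Decomposition]\label{thm:par}
There is a randomized parallel algorithm that, given an $m$-edge graph $G$ and $\phi\in(0,1)$, with high probability computes a $\phi$-expander decomposition with error $O(\phi m\log n\log\log n)$ in which every cluster is also a $\phi/6$-flow expander. It uses $\Ot(m)$ work and $\Ot(1)$ span.
\end{theorem}

\begin{theorem}[Distributed Expander Decomposition]\label{thm:dist}
A decomposition with the same guarantees can be computed with high probability in $\Ot(1/\phi)$ rounds of the \textsc{Congest} model.
\end{theorem}

Table~\ref{tab} compares these results with earlier ones. Theorem~\ref{thm:par} is new even as a sequential result. Our hidden polylogarithmic factors are large, and we make no claim of practicality.

\begin{table}[h]
\centering
\begin{tabular}{lcccc}
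\hline
 & Overhead & Work & Span & Rounds\\
\hline
\cite{CMPS25} & $\Ot(1)$ & $\Ot(m/\phi^2)$ & $\Ot(1/\phi^4)$ & $\Ot(1/\phi^4)$\\
\cite{LNPS23,AKL24} & $\Ot(1)$ & $\Ot(m)$ & $\Ot(1)$ & --\\
\cite{ADK23} & $O(\log^2 n)$ & $\Ot(m/\phi)$ & -- & --\\
\cite{Vau26} & $O(\log^2 n)$ & $\Ot(m)$ & -- & --\\
\cite{Ana26} & $O(\log n\log\log n)$ & polynomial & -- & --\\
This article & $O(\log n\log\log n)$ & $\Ot(m)$ & $\Ot(1)$ & $\Ot(1/\phi)$\\
\hline
\end{tabular}
\caption{Algorithms for expander decomposition.}\label{tab}
\end{table}

The number of rounds is nearly optimal. This holds even if messages are unbounded and the algorithm only has to mark the edges between clusters.

\begin{theorem}[Round Lower Bound]\label{thm:rounds}
There are constants $c,C>0$ with the following property. Let $\kappa\ge1$ and $C\log n/\sqrt n\le\phi\le c/\kappa$. A distributed algorithm that with probability $1-1/n$ finds a $\phi$-expander decomposition of the $\sqrt n\times\sqrt n$ torus with overhead $\kappa$ needs $\Omega(1/(\kappa\phi))$ rounds.
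\end{theorem}

We fall short of the optimal overhead by a factor $\log\log n$. Anand \cite{Ana26} proved that a graph that is not a $\phi$-flow expander has a set $S$ of at most half the volume with
\[
|E(S,V\setminus S)|\le O(\phi\log\log n)\cdot\deg(S)\log\frac{\deg(V)}{\deg(S)} .
\]
Our analysis rests on the same dichotomy. Anand conjectured that the factor $\log\log n$ can be dropped from this \emph{fine-grained flow-cut gap}, which would yield overhead $O(\log n)$. The conjecture is false.

\begin{theorem}[Fine-Grained Flow-Cut Gap]\label{thm:gap}
There are infinitely many graphs with degrees $3$ and $4$ in which the average distance is $\Omega(\log n\sqrt{\log\log n})$, although every nonempty set $S$ with $|S|\le n/2$ has $|E(S,V\setminus S)|=\Omega(|S|\log(n/|S|)/\log n)$.
\end{theorem}

A bounded-degree $\phi$-flow expander has average distance $O(1/\phi)$, so the gap is $\Omega(\sqrt{\log\log n})$. This does not rule out overhead $O(\log n)$ by another argument.

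\subsection{Our Techniques}

We keep the outline of \cite{SW19,CMPS25}: for each cluster, either find a sparse cut and recurse, or certify that it nearly expands and trim it.

\paragraph{A Tournament Instead of Cut-Matching.} We place $2^N$ tokens, each with its own label, on the vertices in proportion to degree. Labels duel in pairs. The loser's tokens vanish, the winner's tokens double, and a single-commodity flow rebalances the tokens. After $N=O(\log n)$ levels, one uniformly random label covers almost the whole graph. Averaged over the randomness, we have routed almost all of the product demand, with congestion about the sum of the $N$ capacities.

\paragraph{Many Small Pieces from One Failed Flow.} With equal capacities at all levels, this gives overhead $O(\log^2n)$. We instead use capacity about $1/(\phi L\log\log n)$ when $2^L$ labels remain. These capacities sum to $O(1/\phi)$. A failure at level $L$ gives a cut that is $L$ times denser. We can pay for it if its pieces are about $2^L$ times smaller than the cluster, by the charging argument of \cite{Sey95,BJS26,Ana26}.

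To find such pieces, we draw the outcomes of the duels from the coordinates of an error-correcting code, and solve one vector-valued flow problem for all coordinates together. If it fails, the dual vectors correlate with the codewords of nearby labels. Each vertex list-decodes its own dual vector, and the decoded labels define all the pieces at once.

\paragraph{Flows in Few Rounds.} We only need flows up to a small additive error. Extragradient steps \cite{Nem04} find them in $\Ot(1/\phi)$ local iterations. In the parallel model we use the congestion approximators of \cite{AKL24}, in the spirit of \cite{She13}.

\paragraph{Trimming with Approximate Flows.} As in \cite{CMPS25}, we raise the sink capacities gradually. As in \cite{LL25}, each iteration improves either the flow or the cut. Missing mass serves as the source, as it does in \cite{Vau26}.

\subsection{Roadmap}

Section~\ref{sec:tour} presents the tournament and Section~\ref{sec:trim} the trimming step. Section~\ref{sec:flow} implements the subroutines stated in Section~\ref{sec:prelim}. Appendix~\ref{sec:main} derives Theorems~\ref{thm:par} and~\ref{thm:dist}, Appendix~\ref{sec:lower} proves Theorems~\ref{thm:rounds} and~\ref{thm:gap}, and Appendix~\ref{sec:review} reviews earlier algorithms.

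\section{Preliminaries}\label{sec:prelim}

\paragraph{Graphs.} The input graph is simple, unweighted and has no isolated vertices. Degrees and $n$ always refer to the input graph, $n$ exceeds a large constant, and logarithms are binary. We write $E[U]$ for the edges of $G[U]$, and $x(S)=\sum_{v\in S}x(v)$. We assume $1/n^2\le\phi\le1/6$. For smaller $\phi$ the connected components are a valid output, and for larger $\phi$ the singletons are. We fix $\Lambda=1/(6\phi)$.

\paragraph{Linear Algebra.} On $\R^Q$ we use the \emph{averaged} inner product $\ip{z}{z'}=\frac1Q\sum_jz(j)z'(j)$ and its norm $\norm{\cdot}$. The usual $\ell_p$ norms are written $|\cdot|_p$. Let $z^+$ be the coordinatewise positive part of $z$, and let $Y=\{y\in\R^Q:y\ge0,\ \norm{y}\le1\}$. Then $\max_{y\in Y}\ip{z}{y}=\norm{z^+}$.

\paragraph{Flows.} Edges are oriented arbitrarily, and $B$ is the incidence matrix of the subgraph at hand. Thus $(By)_e=y_u-y_v$ for $e=(u,v)$, and $(B^TF)_v$ is the net flow out of $v$. Flows and potentials may take values in $\R^Q$. For a scalar flow, $f(u,v)=-f(v,u)$ is the flow from $u$ to $v$.

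\paragraph{Models.} In the \textsc{Congest} model, the vertices know $n$ and $\phi$, and each edge carries $O(\log n)$ bits per round. Every set $U$ that we process there comes with a tree of depth $\Ot(1/\phi)$ in $G$ that contains $U$. We use it for sums, prefix sums and broadcasts. An algorithm on $U$ is \emph{fast} if, with high probability, it takes $\Ot(\deg(U))$ work and $\Ot(1)$ span in parallel, and $\Ot(1/\phi)$ rounds using only $G[U]$ and the tree. Real numbers are kept to precision $1/\mathrm{poly}(n)$.

We often have a random variable $W\le M$ with $\E W\ge\zeta M$ and $\zeta=\widetilde\Omega(1)$. Then $W\ge\zeta M/2$ with probability at least $\zeta/2$. So \emph{repeated sampling} finds such an outcome in $\Ot(1)$ trials with high probability.

\paragraph{Subroutines.} The following three lemmas are proved in Section~\ref{sec:flow}. In the first two, the output is always correct and only the resources are random.

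\begin{lemma}[Flow Oracle]\label{lem:oracle}
Let $U\subseteq V$, $Q=\Ot(1)$, $2\le1/\delta=\Ot(1)$ and $1\le\lambda=\Ot(1/\phi)$. For $v\in U$ let $b_v\in\R^Q$ have entries between $-\deg(v)/\delta$ and $\mathrm{poly}(n)$, and put $X=\sum_v\norm{b_v^+}$. For $e\in E[U]$ let $K_e$ be the ball $\{z:\norm z\le\lambda\}$ or, if $Q=1$, a closed interval with $0\in K_e\subseteq[-\lambda,\lambda]$. Put $h_e(z)=\max_{z'\in K_e}\ip{z'}{z}$. A fast algorithm computes $F_e$ within distance $\delta\lambda$ of $K_e$, and $y_v\in Y$, such that
\begin{equation}\label{eq:oracle}
\sum_{v}\Big(\norm{(b-B^TF)_v^+}-\delta\deg(v)\Big)^++\sum_{e}\Big(h_e((By)_e)-\delta\Big)^+\le\sum_v\ip{b_v}{y_v}+\delta X .
\end{equation}
\end{lemma}

\begin{lemma}[Transport]\label{lem:transport}
Let $f$ be an integral flow on $G[U]$ with $|f|_\infty=\Ot(1/\phi)$. Suppose that each vertex $v$ submits at most $(B^Tf)_v^+$ tokens of $O(\log n)$ bits, and that there are $\Ot(\deg(U))$ tokens in total. A fast algorithm loses at most $\deg(U)$ of them and delivers the rest so that
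\begin{enumerate}
\item each vertex $v$ receives at most $(-B^Tf)_v^+$ tokens, and
\item for every pseudometric $\rho$ on $U$, the distances from sender to receiver sum to at most $\sum_e|f_e|\rho(e)$.
\end{enumerate}
\end{lemma}

\begin{lemma}[Low-Diameter Partition]\label{lem:ldd}
Let $H$ be a network with $\mathrm{poly}(n)$ vertices and let $r\ge1$ be an integer. With high probability, $\Ot(r)$ rounds suffice to partition its vertices so that at most $|E(H)|/r$ edges join different parts. Each part is contained in a tree of depth $\Ot(r)$ in $H$, and each vertex lies in $O(\log n)$ of these trees.
\end{lemma}

\section{The Tournament}\label{sec:tour}

In this section we fix a set $U\subseteq V$ and write $\partial S=|E(S,U\setminus S)|$. We either split $U$ or certify that it nearly expands.

\begin{definition}[Split]
For $g\ge1$, a \emph{$g$-split} of $U$ is a family of disjoint pieces $P_1,P_2,\ldots\subseteq U$, with union $P$, such that $\deg(P_i)\le2^{-g}\deg(U)$ for all $i$, $\deg(P)=\widetilde\Omega(\deg(U))$, and
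\[
\cut=O(\phi g\log\log n)\cdot\deg(P).
\]
Here $\cut$ counts the edges of $G[U]$ that join two different sets among $P_1,P_2,\ldots$ and $U\setminus P$.
\end{definition}

\begin{definition}[Certificate]
A \emph{certificate} for $U$ is a vector $\Delta\in\R_{\ge0}^U$ with $\Delta(U)\le\deg(U)/(1000\log n)$ such that $\deg(S)\le\Lambda\,\partial S+\Delta(S)$ for all $S\subseteq U$ with $\deg(S)\le\deg(U)/2$.
\end{definition}

\begin{lemma}[Split or Certify]\label{lem:tour}
There is a fast algorithm that with high probability returns a $g$-split of $U$ for some $g\ge1$, or a certificate for $U$.
\end{lemma}

\subsection{The Algorithm}

\paragraph{Parameters.} Let $\eps=10^{-5}/\log^2n$. Let $M=2^N$ be the smallest power of two that is at least $\deg(U)/\eps$, and let $R=M/\deg(U)$. Then $N\le3\log n$ and $1/\eps\le R<2/\eps$. By rounding prefix sums we find integers $\mu(v)$ with $|\mu(v)-R\deg(v)|<1$ and $\mu(U)=M$. In particular $\mu(v)=(1\pm\eps)R\deg(v)$. For $L\ge1$ define
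\[
L_0=\lceil\log(8/\eps^3)\rceil,\qquad g_L=\max\{1,L-L_0\},\qquad \eta=\sum_{1\le L\le3\log n}\frac1{g_L},\qquad \lambda_L=\frac{R\Lambda}{6\eta g_L}.
\]
Then $\eta=O(\log\log n)$, $1\le\lambda_L=\Ot(1/\phi)$ and $\sum_{L=1}^N2\lambda_L\le R\Lambda/3$.

\paragraph{The Code.} We use the usual concatenation of a Reed--Solomon code with a Hadamard code. Let $q$ be the smallest power of two that is at least $3\eps^{-7}\log n$. Read a bit string $c$ of length $L-1<N$ as the coefficients of a polynomial $p_c$ over $\mathbb F_q$. A \emph{scenario} is a triple $j=(x,u,\beta)\in\mathbb F_q\times\mathbb F_q\times\{\pm1\}$, so there are $Q=2q^2=\Ot(1)$ scenarios. Define $\sigma_c\in\{\pm1\}^Q$ by
\[
\sigma_c(x,u,\beta)=\beta\,(-1)^{u\cdot p_c(x)},
\]
where the dot product views $\mathbb F_q$ as $\mathbb F_2^{\log q}$. For a uniform scenario $j$, each $\sigma_c(j)$ is a fair sign.

\paragraph{Tokens.} Initially there is one token for each label in $\{0,1\}^N$, and $\mu(v)$ of them lie on $v$. The levels are $L=N,N-1,\ldots,1$. At the start of level $L$, labels have $L$ bits, each label is carried by at most $2^{N-L}$ tokens, and each vertex $v$ holds at most $\mu(v)$ tokens.

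A token with label $(c,s)$, where $s$ is the last bit, takes part in \emph{duel} $c$. It \emph{wins} in scenario $j$ if $(-1)^s\sigma_c(j)=1$. A winner is replaced by two tokens with label $c$, and a loser is removed. The surplus on $v$ in scenario $j$ is therefore
\begin{equation}\label{eq:b}
b_v(j)=\sum_{\text{tokens }(c,s)\text{ on }v}\big(1+(-1)^s\sigma_c(j)\big)-\mu(v).
\end{equation}
Note that $|b_v(j)|\le\mu(v)$. Also $\sum_vb_v(j)\le0$, because each of the $2^{L-1}$ duels leaves at most $2^{N-L+1}$ tokens. Algorithm~\ref{alg:tour} describes one run. It clearly maintains the invariants above.

\begin{algorithm}[h]
\caption{\textsc{Tournament}$(U)$}\label{alg:tour}
\DontPrintSemicolon
\For{$L=N,N-1,\ldots,1$}{
Apply Lemma~\ref{lem:oracle} to the vectors \eqref{eq:b}, with balls of radius $\lambda_L$ and $\delta=\eps/3$, to get $F,y$.\;
$\val\gets\sum_v\ip{b_v}{y_v}-\lambda_L\sum_{uv\in E[U]}\norm{y_u-y_v}$.\;
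\lIf{$\val\ge4\eps M$}{\textbf{stop} and report $(L,b,y)$.}
Draw a uniform scenario $j$ and carry out all duels.\;
Let $f$ be the flow $F(j)$, rounded towards zero on each edge.\;
Each $v$ submits $\min\{b_v(j)^+,(B^Tf)_v^+\}$ tokens to Lemma~\ref{lem:transport}.\;
Each $v$ deletes its tokens in excess of $\mu(v)$.\;
}
\end{algorithm}

\subsection{Runs That Finish}

The \emph{origin} of a token is the vertex that held its initial ancestor. Let $D(u,v)$ be the expected number of tokens with origin $u$ that lie on $v$ after level $1$. A run that stops contributes zero.

\begin{claim}\label{clm:demand}
We have $D(u,v)\le\mu(u)\mu(v)/M$ for all $u,v\in U$. Every pseudometric $\rho$ on $U$ satisfies
\[
\sum_{u,v}D(u,v)\rho(u,v)\le\frac{R\Lambda}3\sum_{e\in E[U]}\rho(e).
\]
\end{claim}
\begin{proof}
Draw the $N$ scenarios in advance. Exactly one initial label wins at all levels, and all final tokens descend from it. The scenarios are independent, so each label is this champion with probability $2^{-N}$. The champion thus starts on $u$ with probability $\mu(u)/M$. Since $v$ ends with at most $\mu(v)$ tokens, the first bound follows.

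Let $Z$ be the sum over all current tokens of the $\rho$-distance between origin and position. Initially $Z=0$. Condition on the state just before a scenario is drawn. Every token wins with probability $1/2$, so the duels preserve the expectation of $Z$. The transport increases $Z$ by at most $\sum_e|f_e|\rho(e)$, and $\E|f_e|\le\norm{F_e}\le2\lambda_L$. Deleting tokens and stopping only decrease $Z$. Now sum over the levels.
\end{proof}

\begin{claim}\label{clm:loss}
When a run stops or finishes, the expected number of tokens is at least $(1-7N\eps)M$.
\end{claim}
\begin{proof}
The duels preserve the expected number of tokens. Consider a level at which the run does not stop. We have $h_e(z)=\lambda_L\norm z$, and each of $X$, $\deg(U)$ and $|E[U]|$ is at most $M$. So \eqref{eq:oracle} gives $\sum_v\norm{(b-B^TF)_v^+}\le\val+3\delta M\le5\eps M$.

Whatever the sign of $(B^Tf)_v$, vertex $v$ deletes at most $(b_v(j)-(B^Tf)_v)^+$ tokens. Rounding the flow changes this number by at most $\deg(v)$, and the transport loses at most $\deg(U)$ tokens. The expected loss in this level is thus at most $5\eps M+2\deg(U)\le7\eps M$.
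\end{proof}

\subsection{Runs That Stop}

We first show how a vertex decodes its dual vector. For $y\in Y$ and a duel $c$, let $w_y(c)=(|\ip{\sigma_c}{y}|-\eps)^+\in[0,1]$.

\begin{claim}\label{clm:decode}
For $y\in Y$, the vector $w_y$ has at most $2/\eps^2$ nonzero entries and can be computed in time $\Ot(1)$. For $y,y'\in Y$ we have $|w_y-w_{y'}|_2\le\sqrt2\norm{y-y'}$. In particular $|w_y|_2\le\sqrt2$.
\end{claim}
\begin{proof}
For $c\ne c'$ we have $\ip{\sigma_c}{\sigma_{c'}}=\Pr_x[p_c(x)=p_{c'}(x)]\le N/q\le\eps^7$. So if $T$ is a set of at most $\eps^{-7}$ duels, the Gram matrix of their codewords has norm at most $2$. Hence
\[
\sum_{c\in T}\ip{\sigma_c}{z}^2\le2\norm z^2\qquad\text{for all }z\in\R^Q .
\]
Taking $z=y$ shows that $w_y$ cannot have $\lceil2/\eps^2\rceil$ nonzero entries. Taking $z=y-y'$, with $T$ the union of the two supports, gives the Lipschitz bound.

To compute $w_y$, put $\hat y(x,a)=\E_{u,\beta}[y(x,u,\beta)\,\beta(-1)^{u\cdot a}]$ for $x,a\in\mathbb F_q$. Bessel's inequality gives $\E_x\sum_a\hat y(x,a)^2\le1$. So the set $\mathcal P$ of points $(x,a)$ with $|\hat y(x,a)|>\eps/2$ has size at most $4q/\eps^2$. Suppose that the graph of $p_c$ contains $\pi q$ of these points. By Cauchy--Schwarz,
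\[
|\ip{\sigma_c}{y}|=|\E_x\,\hat y(x,p_c(x))|\le\eps/2+\sqrt\pi .
\]
If $w_y(c)>0$, then $\pi q>\eps^2q/4\ge\sqrt{N|\mathcal P|}$. The algorithm of Guruswami and Sudan \cite{GS99} lists all polynomials of degree at most $N$ through more than $\sqrt{N|\mathcal P|}$ points of $\mathcal P$, in time $\mathrm{poly}(q)$. We evaluate $w_y$ on this list.
\end{proof}

\begin{claim}\label{clm:split}
If a run stops at level $L$, a fast algorithm finds a $g_L$-split with high probability.
\end{claim}
\begin{proof}
We construct random disjoint pieces, each of volume at most $2^{-g_L}\deg(U)$, whose union $P$ satisfies
\begin{equation}\label{eq:goal}
\E\big[\mu(P)-\lambda_L\cdot\cut/5\big]\ge\eps M/\sqrt Q .
\end{equation}
Repeated sampling then finds an outcome of value at least $\eps M/(2\sqrt Q)$. For this outcome, $\deg(P)=\widetilde\Omega(\deg(U))$ and $\cut\le5\mu(P)/\lambda_L\le360\,\phi\eta g_L\deg(P)$, as required.

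\smallskip\noindent\emph{Case $L\le L_0$.} Here $g_L=1$. Draw a uniform scenario $j$ and a uniform $\theta\in[0,\sqrt Q]$, and let $S=\{v:y_v(j)>\theta\}$. We have $0\le y_v(j)\le\sqrt Q$ and $\E_j|y_u(j)-y_v(j)|\le\norm{y_u-y_v}$. Therefore
\[
\E\Big[\sum_{v\in S}b_v(j)-\lambda_L\,\partial S\Big]\ge\val/\sqrt Q .
\]
Since $|b_v(j)|\le\mu(v)$ and $\sum_vb_v(j)\le0$, the sum over $S$ is at most $\min\{\mu(S),\mu(U\setminus S)\}$. Let the only piece be whichever of $S$ and $U\setminus S$ has smaller volume. Then \eqref{eq:goal} holds.

\smallskip\noindent\emph{Case $L>L_0$.} Write $w_v=w_{y_v}$. Let $H$ be the graph on the pairs $(v,c)$ with $w_v(c)>0$, in which $(u,c)$ and $(v,c)$ are adjacent if $uv\in E[U]$. We partition these pairs into \emph{groups}. All pairs in a group have the same $c$, and at most $\eps M/\lambda_L$ edges of $H$ join different groups. In parallel, we simply group by $c$. In the distributed model, $G[U]$ simulates $H$ with slowdown $\Ot(1)$. As $H$ has at most $M/\eps$ edges, we can use Lemma~\ref{lem:ldd} with $r=\lceil\lambda_L/\eps^2\rceil$. This also gives each group a tree on which to communicate.

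Discard every group whose vertices have total $\mu$-weight above $2^{N-L+2}/\eps^3$. The vertex set of each remaining group has volume at most $8\eps^{-3}2^{-L}\deg(U)\le2^{-g_L}\deg(U)$. All groups together weigh at most $2M/\eps^2$, so at most $\eps M/2^{N-L+1}$ are discarded. Each duel has at most $2^{N-L+1}$ tokens. Hence at most $\eps M$ tokens take part in a duel that has a discarded group.

For a remaining group $C$, let $a_v(C)=w_v(c)$ if $(v,c)\in C$, and let $a_v(C)=0$ if $C$ has no pair with first entry $v$. Each edge of $H$ between groups adds at most $\sqrt2$ to one distance. So Claim~\ref{clm:decode} gives $|a_v|_2\le\sqrt2$ and
\[
\sum_{uv\in E[U]}|a_u-a_v|_2\le\sqrt2\Big(\sum_{uv\in E[U]}\norm{y_u-y_v}+\eps M/\lambda_L\Big).
\]
Since $y_v\ge0$ and $v$ holds at most $\mu(v)$ tokens, \eqref{eq:b} yields
\[
\sum_v\ip{b_v}{y_v}\le\sum_v\sum_{(c,s)\text{ on }v}|\ip{\sigma_c}{y_v}|\le\sum_v\sum_{(c,s)\text{ on }v}w_v(c)+\eps M\le\sum_v\mu(v)|a_v|_2+2\eps M .
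\]
Combining the last two displays with $\val\ge4\eps M$, we get
\begin{equation}\label{eq:embed}
\sum_v\mu(v)|a_v|_2\ge\frac{\lambda_L}{\sqrt2}\sum_{uv\in E[U]}|a_u-a_v|_2+\eps M .
\end{equation}

We round by correlated sampling, as in \cite{KT02}. Draw a uniform $\theta\in[0,2]$ and let $P=\{v:|a_v|_2>\theta\}$. For $v\in P$, put $\hat a_v=a_v/|a_v|_2$ and $\pi_v(C)=\hat a_v(C)^2$. Each group $C$ draws an independent exponential variable $\xi_C$ of rate one. Vertex $v\in P$ joins the piece of the group that minimizes $\xi_C/\pi_v(C)$. Each piece lies within the vertex set of its group, so it is small enough.

Suppose $u,v\in P$, and let $t=|\pi_u-\pi_v|_1/2$. If $\pi_u(C),\pi_v(C)>0$, both vertices choose $C$ with probability
\[
\Big(\sum_{C'}\max\Big\{\frac{\pi_u(C')}{\pi_u(C)},\frac{\pi_v(C')}{\pi_v(C)}\Big\}\Big)^{-1}\ge\frac{\min\{\pi_u(C),\pi_v(C)\}}{1+t}.
\]
They are thus separated with probability at most $1-\frac{1-t}{1+t}\le2t\le2|\hat a_u-\hat a_v|_2$. Next,
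\[
|a_u-a_v|_2^2=(|a_u|_2-|a_v|_2)^2+|a_u|_2|a_v|_2|\hat a_u-\hat a_v|_2^2 .
\]
So an edge $uv$ is cut with probability at most
\[
\tfrac12\big||a_u|_2-|a_v|_2\big|+\min\{|a_u|_2,|a_v|_2\}\,|\hat a_u-\hat a_v|_2\le\tfrac32|a_u-a_v|_2 .
\]
Finally $\E\mu(P)=\frac12\sum_v\mu(v)|a_v|_2$. As $3\sqrt2<5$, \eqref{eq:embed} gives $\E[\mu(P)-\lambda_L\cdot\cut/5]\ge\eps M/2$, which implies \eqref{eq:goal}.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:tour}}

Perform $\Theta(\eps^{-2}\log n)$ independent runs. Each has $N$ levels, at most $M=\Ot(\deg(U))$ tokens, and flows with $|f|_\infty\le2\sqrt Q\lambda_L$. So this is fast. If some run stops, return the split from Claim~\ref{clm:split}. Otherwise, let $\hat\nu(v)\le\mu(v)$ be the average final number of tokens on $v$, and return $\Delta=3(\mu-\hat\nu)/R$.

Put $\nu(v)=\sum_uD(u,v)$. By Hoeffding's inequality and Claim~\ref{clm:loss}, with high probability either some run stops or
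\begin{equation}\label{eq:conc}
\nu(v)\ge\hat\nu(v)-\eps\mu(v)\ \text{ for all }v\in U,\qquad\text{and}\qquad M-\hat\nu(U)\le8N\eps M .
\end{equation}
Assume \eqref{eq:conc}. Then $\Delta(U)\le24N\eps\deg(U)\le\deg(U)/(1000\log n)$. Let $\deg(S)\le\deg(U)/2$, so that $\mu(S)\le(1+\eps)M/2$. Claim~\ref{clm:demand}, applied to the cut metric of $S$, gives
\[
(1-\eps)\mu(S)-\frac R3\Delta(S)\le\nu(S)\le\frac{R\Lambda}3\,\partial S+\frac{\mu(S)^2}M\le\frac{R\Lambda}3\,\partial S+\frac{1+\eps}2\mu(S).
\]
Since $\frac{1-3\eps}2\mu(S)\ge\frac R3\deg(S)$, the vector $\Delta$ is a certificate.\qed

\section{The Trimming Step}\label{sec:trim}

\begin{lemma}[Trimming]\label{lem:trim}
Given a certificate $\Delta$ for $U$, a fast algorithm finds with high probability a set $A\subseteq U$ with $\deg(A)\ge\deg(U)/2$ such that
\begin{equation}\label{eq:trim}
\Delta(S)+\Lambda|E(S,U\setminus A)|\le2\Lambda|E(S,A\setminus S)|+\deg(S)/2\qquad\text{for all }S\subseteq A .
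\end{equation}
In particular, $G[A]$ is a $\phi$-expander and $|E(A,U\setminus A)|\le3\phi\deg(A)$.
\end{lemma}

\subsection{The Algorithm}

Let $I=\lceil20\log n\rceil$, $\gamma=1/(8I)$ and $\delta=\gamma/100$. For $i\le I$ put $\Lambda_i=(1+4i\delta)\Lambda\le2\Lambda$. After $i$ iterations we hold a set $A$ and a flow $f$ on $G[A]$ with $|f|_\infty\le\Lambda_i$. The \emph{excess} of $v\in A$ is
\[
x(v)=\Big(\Delta(v)+\Lambda|E(\{v\},U\setminus A)|-(B^Tf)_v-2i\gamma\deg(v)\Big)^+ .
\]
The \emph{gain} of a set $S\subseteq A$ is
\[
\mathrm{gain}(S)=x(S)-\gamma\deg(S)-\sum_{uv\in E:\ u\in S,\ v\in A\setminus S}\big(\Lambda_i-f(u,v)\big)\le x(A).
\]

\begin{algorithm}[h]
\caption{\textsc{Trimming}$(U,\Delta)$}\label{alg:trim}
\DontPrintSemicolon
$A\gets U$; $f\gets0$.\;
\For{$i=0,\ldots,I-1$}{
Apply Lemma~\ref{lem:oracle} to $A$ with $Q=1$, $b=x-\gamma\deg$, $K_e=[-\Lambda_i-f_e,\Lambda_i-f_e]$ and $\lambda=4\Lambda$, to get $F,y$.\;
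\eIf{$\sum_v\big(b_v-(B^TF)_v-\delta\deg(v)\big)^+\le x(A)/2$}{
$f\gets f+F$.\;
}{
Sample $S=\{v:y_v>\theta\}$ with $\theta$ uniform in $[1/8,9/8]$ until $\mathrm{gain}(S)\ge x(A)/8$.\label{ln:sample}\;
$A\gets A\setminus S$; restrict $f$ to $G[A]$.\;
}
}
\Return $A$.
\end{algorithm}

\subsection{Correctness and Runtime}

\begin{claim}\label{clm:gain}
In Line~\ref{ln:sample}, $\E\,\mathrm{gain}(S)\ge x(A)/4$.
\end{claim}
\begin{proof}
Write $\chi=x(A)\ge\sum_vb_v^+$. The test failed, so \eqref{eq:oracle} gives
\[
\sum_vb_vy_v-\sum_e\big(h_e((By)_e)-\delta\big)^+\ge(1/2-\delta)\chi .
\]
In particular $\sum_vb_vy_v\ge0$, and so $\gamma\sum_v\deg(v)y_v\le\chi$. Let $y'=(y-1/8)^+=\E\mathbf 1_S$. Its support has volume at most $8\chi/\gamma$. Hence at most $8\chi/\gamma$ edges have $(By')_e\neq0$, and each of them has $h_e((By')_e)\le h_e((By)_e)$. Also $\sum_vb_vy'_v\ge\sum_vb_vy_v-\chi/8$. Since $\mathrm{gain}(S)=b(S)-\sum_eh_e((B\mathbf 1_S)_e)$, we obtain
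\[
\E\,\mathrm{gain}(S)=\sum_vb_vy'_v-\sum_eh_e((By')_e)\ge\Big(\frac12-\delta-\frac18-\frac{8\delta}\gamma\Big)\chi\ge\frac\chi4 .\qedhere
\]
\end{proof}

\begin{claim}\label{clm:progress}
Each iteration maintains the bound on $f$ and reduces the total excess to at most $7/8$ of its value. If it removes a set $S$, the total excess drops by at least $\gamma\deg(S)$.
\end{claim}
\begin{proof}
In the first branch, $|f+F|_\infty\le\Lambda_i+4\delta\Lambda=\Lambda_{i+1}$. The new excess of $v$ is at most $(x(v)-(B^TF)_v-2\gamma\deg(v))^+$, so the total excess at least halves.

In the second branch, the excess $x(S)$ disappears. For each edge $uv$ with $u\in S$ and $v\in A\setminus S$, vertex $v$ gains $\Lambda$ units of source and loses $f(u,v)$ units of inflow. This raises its excess by at most $\Lambda_i-f(u,v)\ge0$. So the total excess drops by at least $\mathrm{gain}(S)+\gamma\deg(S)$.
\end{proof}

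\begin{proof}[Proof of Lemma~\ref{lem:trim}]
By Claim~\ref{clm:gain}, each sample succeeds with probability at least $1/8$, so the algorithm is fast. The initial excess is $\Delta(U)\le n^2$. By Claim~\ref{clm:progress}, the removed volume is at most $\Delta(U)/\gamma\le\deg(U)/2$, and the final excess is at most $n^2(7/8)^I\le1/4$. Since $2I\gamma=1/4$, every $v\in A$ finally satisfies
\[
\Delta(v)+\Lambda|E(\{v\},U\setminus A)|\le(B^Tf)_v+\deg(v)/2 .
\]
Summing over $S$ gives \eqref{eq:trim}, and $S=A$ gives the bound on $|E(A,U\setminus A)|$. If $S\subseteq A$ has $\deg(S)\le\deg(A)/2$, the certificate and \eqref{eq:trim} yield $\deg(S)\le3\Lambda|E(S,A\setminus S)|+\deg(S)/2$. This says $|E(S,A\setminus S)|\ge\phi\deg(S)$.
\end{proof}

\section{Parallel and Distributed Flows}\label{sec:flow}

\subsection{Proof of Lemma~\ref{lem:oracle}}

If $X\le\delta$, then $F=0$ and $y=0$ satisfy \eqref{eq:oracle}. So assume $X>\delta$.

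\paragraph{The Distributed Algorithm.} Consider the bilinear game $\mathcal L(F,y)=\sum_v\ip{(b-B^TF)_v}{y_v}$, which is minimized over $F_e\in K_e$ and maximized over $y_v\in Y$. Use the Euclidean norm
\[
\mathcal N(F,y)^2=\sum_e\norm{F_e}^2/\lambda^2+\sum_v\deg(v)\norm{y_v}^2 .
\]
Since $\sum_e\norm{(By)_e}^2\le2\sum_v\deg(v)\norm{y_v}^2$, the operator $\mathcal A=(\nabla_F\mathcal L,-\nabla_y\mathcal L)$ is $2\lambda$-Lipschitz in this norm. Let $\Pi$ be the projection onto the feasible set. Starting from $z_0=0$, run the extragradient method
\[
z'_t=\Pi\big(z_t-\mathcal A(z_t)/(2\lambda)\big),\qquad z_{t+1}=\Pi\big(z_t-\mathcal A(z'_t)/(2\lambda)\big).
\]
The standard one-step inequality \cite{Nem04} states that the inner product of $\mathcal A(z'_t)$ with $z'_t-z$ is at most $\lambda\big(\mathcal N(z_t-z)^2-\mathcal N(z_{t+1}-z)^2\big)$, for every feasible $z$. Let $(F,y)$ be the average of the $z'_t$ over $\lceil\lambda/\delta\rceil$ steps. Summing gives, for all feasible $(F',y')$,
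\[
\mathcal L(F,y')-\mathcal L(F',y)\le\delta\,\mathcal N(F',y')^2 .
\]
Let $y'_v$ attain $\norm{(b-B^TF)_v^+}$ if this value exceeds $\delta\deg(v)$, and let $y'_v=0$ otherwise. Let $F'_e$ attain $h_e((By)_e)$ if this value exceeds $\delta$, and let $F'_e=0$ otherwise. This proves \eqref{eq:oracle} without the term $\delta X$.

Each step takes $\Ot(1)$ rounds, because $\mathcal A$ is local and $\Pi$ acts separately on each edge and vertex. Truncating the iterates towards zero keeps them feasible and adds $1/\mathrm{poly}(n)$ to each one-step inequality. The term $\delta X$ absorbs this error.

\paragraph{The Parallel Algorithm.} We use the following result. Here $\mathrm{opt}(r)$ is the least congestion of a flow that routes the demand $r$.

\begin{theorem}[\cite{AKL24}]\label{thm:akl}
Consider a connected undirected graph with $m'$ edges and polynomially bounded capacity ratio. With high probability, in $\Ot(m')$ work and $\Ot(1)$ span, one can compute a matrix $\Phi$ with $|\Phi r|_\infty\le\mathrm{opt}(r)\le\alpha|\Phi r|_\infty$ for all demands $r$, where $\alpha=\Ot(1)$. Within the same bounds one can multiply by $\Phi$ or $\Phi^T$, and route a given demand $r$ with congestion at most $2\,\mathrm{opt}(r)$.
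\end{theorem}

Give each edge of $G[U]$ capacity $\lambda$, and join each $v$ to a new apex vertex with capacity $\deg(v)+\norm{b_v}$. Every vector in $\R^U$ is a demand in this graph, with the apex absorbing its sum. Let $\Phi$ be the matrix from Theorem~\ref{thm:akl}, applied separately to each of the $Q$ coordinates, and put $\Gamma=16\alpha/\delta^2$. Consider the game
\[
\mathcal G(F,z;p)=\sum_v\norm{z_v^+}+\Gamma X\,(p\cdot\Phi r),\qquad r=b-B^TF-z,
\]
which is minimized over $F_e\in K_e$ and $\norm{z_v}\le\norm{b_v}$, and maximized over $|p|_1\le1$. Every coordinate of $r$ is routable with congestion $2\sqrt Q$, so $|\Phi r|_\infty\le2\sqrt Q$.

Given $p$, we can compute vectors $w_v$ such that the second term equals $\sum_v\ip{r_v}{w_v}$. Let $y_v$ be the projection of $w_v$ onto $Y$. A best response lets $F_e$ attain $h_e((Bw)_e)$. It lets $z_v$ be the vector of norm $\norm{b_v}$ in direction $w_v-y_v$, or zero if $w_v=y_v$. Indeed, $\norm{z_v^+}\ge\ip{z_v}{y_v}$, with equality in this direction. The value of the best response is
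\[
\sum_v\ip{b_v}{w_v}-\sum_eh_e((Bw)_e)-\sum_v\norm{b_v}\norm{w_v-y_v}\ \le\ \mathcal D(y):=\sum_v\ip{b_v}{y_v}-\sum_eh_e((By)_e).
\]
The inequality uses that the projection is nonexpansive, and monotone when $Q=1$.

Update $p$ by multiplicative weights \cite{AHK12} against these responses for $O(Q\Gamma^2\delta^{-2}\log n)$ iterations. Let $\bar F,\bar z,\bar r$ be the averages, and let $y$ be the iterate with the largest $\mathcal D(y)$. The regret bound and convexity give
\[
\sum_v\norm{\bar z_v^+}+\Gamma X|\Phi\bar r|_\infty\le\mathcal D(y)+\delta X/2 .
\]
As $\mathcal D(y)\le X$, we have $|\Phi\bar r|_\infty\le2/\Gamma$. So we can route each coordinate of $\bar r$ with congestion $\delta^2/4$. This writes $\bar r=B^TF'+z'$, where $\norm{F'_e}\le\delta\lambda$ and
\[
\norm{z'_v}\le\frac{\delta^2}4\big(\deg(v)+\norm{b_v}\big)\le\delta\deg(v)+\frac\delta2\norm{b_v^+}.
\]
For $F=\bar F+F'$ we have $b-B^TF=\bar z+z'$, and \eqref{eq:oracle} follows. The guarantees of the lemma can be checked directly, so we start over if Theorem~\ref{thm:akl} fails.\qed

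\subsection{Proof of Lemma~\ref{lem:transport}}

\paragraph{The Distributed Algorithm.} Assume $f\neq0$ and let $\lambda=|f|_\infty$. Replace each edge $e$ by $|f_e|$ parallel arcs in the direction of the flow. Each vertex pairs up as many of its incoming and outgoing arcs as possible. This defines arc-disjoint trails, of which $(B^Tf)_v^+$ start at $v$ and $(-B^Tf)_v^+$ end at $v$. Each token follows its own trail and is dropped if it has not arrived after $\lambda$ steps. There are at most $\lambda|E[U]|$ arcs, so at most $|E[U]|$ tokens are dropped. Both properties follow.

As in \cite{LMR94}, each token starts after an independent uniform delay in $\{1,\ldots,\lambda\}$. By a Chernoff bound, each edge then carries $O(\log n)$ tokens per step with high probability. So $O(\lambda\log n)$ rounds suffice.

\paragraph{The Parallel Algorithm.} We shortcut the flow, an idea from \cite{AKL24}. View $f$ as a set of at most $|E[U]|$ weighted arcs. In each step, every arc is offered to a uniformly random endpoint. Each vertex $v$ lays out its offered incoming arcs as consecutive intervals starting at zero, and likewise its offered outgoing arcs. Wherever arcs $(u,v)$ and $(v,w)$ overlap, it replaces the overlapping weight by an arc $(u,w)$. Loops are deleted.

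A vertex with $k$ offered arcs produces at most $k$ arcs, including leftovers. So the number of arcs never grows, and a step takes $\Ot(\deg(U))$ work and $\Ot(1)$ span. Net outflows are preserved, and the total weighted $\rho$-length never grows.

Let $\Psi=\sum_v\min\{\mathrm{in}(v),\mathrm{out}(v)\}$. With probability at least $1/4$, a vertex is offered at least half of its incoming weight and at least half of its outgoing weight. So a step reduces $\Psi$ by at least $\Psi/8$ in expectation. As $\Psi$ is an integer, it is zero after $O(\log n)$ steps with high probability. Then no vertex has both incoming and outgoing arcs. We assign the tokens to the arcs by prefix sums and lose none.\qed

\subsection{Proof of Lemma~\ref{lem:ldd}}

We use the exponential-shift clustering of \cite{MPX13}. With rate $1/s$, it takes $O(s\log n)$ rounds, and its clusters have spanning trees of depth $O(s\log n)$ with high probability. Any fixed ball of radius $s$ lies in a single cluster with probability at least $e^{-2}$. Compute $t=\Theta(\log n)$ independent clusterings with $s=tr$. With high probability, every ball of radius $s$ lies in a cluster of one of them.

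For a cluster $C$, let $C_i$ be the set of vertices whose ball of radius $i$ lies in $C$. For $i=1,\ldots,s$, the sets of edges leaving $C_i$ are disjoint and lie inside $C$. The cluster counts them by pipelining. It then chooses as its \emph{core} a set $C_i\supseteq C_s$ with at most $|E(H[C])|/s$ leaving edges. Each vertex joins the first core that contains it, and this part uses the tree of the cluster. Every edge between parts leaves a core, so there are at most $t|E(H)|/s=|E(H)|/r$ such edges.\qed

\begin{thebibliography}{CMPS25}
\small
\bibitem[AALG18]{AALG18} V. L. Alev, N. Anari, L. C. Lau, and S. Oveis Gharan. Graph clustering using effective resistance. ITCS 2018.
\bibitem[ADK23]{ADK23} D. Agassy, D. Dorfman, and H. Kaplan. Expander decomposition with fewer inter-cluster edges using a spectral cut player. ICALP 2023.
\bibitem[AHK12]{AHK12} S. Arora, E. Hazan, and S. Kale. The multiplicative weights update method: a meta-algorithm and applications. \emph{Theory of Computing}, 2012.
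\bibitem[AKL+24]{AKL24} A. Agarwal, S. Khanna, H. Li, P. Patil, C. Wang, N. White, and P. Zhong. Parallel approximate maximum flows in near-linear work and polylogarithmic depth. SODA 2024. arXiv:2402.14950.
\bibitem[Ana26]{Ana26} A. Anand. Greedy region growing: improved approximations for cutwidth, pathwidth, flow-expander decomposition, and more. arXiv:2610.17237, 2026.
\bibitem[BJS26]{BJS26} N. Bansal, A. Jambulapati, and T. Saranurak. Expander decomposition with almost optimal overhead. ICALP 2026. arXiv:2602.15015.
\bibitem[Car85]{Car85} T. K. Carne. A transmutation formula for Markov chains. \emph{Bull. Sci. Math.}, 1985.
\bibitem[CMPS25]{CMPS25} D. Chen, S. Meierhans, M. Probst Gutenberg, and T. Saranurak. Parallel and distributed expander decomposition: simple, fast, and near-optimal. SODA 2025. arXiv:2410.13451.
\bibitem[CPZ19]{CPZ19} Y.-J. Chang, S. Pettie, and H. Zhang. Distributed triangle detection via expander decomposition. SODA 2019.
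\bibitem[CS19]{CS19} Y.-J. Chang and T. Saranurak. Improved distributed expander decomposition and nearly optimal triangle enumeration. PODC 2019.
\bibitem[CS20]{CS20} Y.-J. Chang and T. Saranurak. Deterministic distributed expander decomposition and routing with applications in distributed derandomization. FOCS 2020.
\bibitem[GS99]{GS99} V. Guruswami and M. Sudan. Improved decoding of Reed--Solomon and algebraic-geometry codes. \emph{IEEE Trans. Inf. Theory}, 1999.
\bibitem[KRV09]{KRV09} R. Khandekar, S. Rao, and U. Vazirani. Graph partitioning using single commodity flows. \emph{J. ACM}, 2009.
\bibitem[KT02]{KT02} J. Kleinberg and \'E. Tardos. Approximation algorithms for classification problems with pairwise relationships: metric labeling and Markov random fields. \emph{J. ACM}, 2002.
\bibitem[KVV04]{KVV04} R. Kannan, S. Vempala, and A. Vetta. On clusterings: good, bad and spectral. \emph{J. ACM}, 2004.
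\bibitem[LL25]{LL25} J. Li and O. Li. A simple and fast algorithm for fair cuts. arXiv:2411.19098.
\bibitem[LMR94]{LMR94} F. T. Leighton, B. Maggs, and S. Rao. Packet routing and job-shop scheduling in $O(\text{congestion}+\text{dilation})$ steps. \emph{Combinatorica}, 1994.
\bibitem[LNPS23]{LNPS23} J. Li, D. Nanongkai, D. Panigrahi, and T. Saranurak. Near-linear time approximations for cut problems via fair cuts. SODA 2023.
\bibitem[LR99]{LR99} F. T. Leighton and S. Rao. Multicommodity max-flow min-cut theorems and their use in designing approximation algorithms. \emph{J. ACM}, 1999.
\bibitem[MPX13]{MPX13} G. Miller, R. Peng, and S. C. Xu. Parallel graph decompositions using random shifts. SPAA 2013.
\bibitem[Nem04]{Nem04} A. Nemirovski. Prox-method with rate of convergence $O(1/t)$ for variational inequalities with Lipschitz continuous monotone operators and smooth convex-concave saddle point problems. \emph{SIAM J. Optim.}, 2004.
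\bibitem[Sey95]{Sey95} P. D. Seymour. Packing directed circuits fractionally. \emph{Combinatorica}, 1995.
\bibitem[She13]{She13} J. Sherman. Nearly maximum flows in nearly linear time. FOCS 2013.
\bibitem[ST04]{ST04} D. Spielman and S.-H. Teng. Nearly-linear time algorithms for graph partitioning, graph sparsification, and solving linear systems. STOC 2004.
\bibitem[SW19]{SW19} T. Saranurak and D. Wang. Expander decomposition and pruning: faster, stronger, and simpler. SODA 2019.
\bibitem[Vau26]{Vau26} T. Vaughn. Cut-matching with attenuation: faster expander decompositions and approximate max flow. arXiv:2611.36753, 2026.
\end{thebibliography}

\appendix

\section{Proof of Theorems~\ref{thm:par} and~\ref{thm:dist}}\label{sec:main}

\subsection{Recursing on Splits}

The algorithm works in phases on disjoint \emph{active} sets, starting from $V$. Singletons become clusters at once. In each phase we apply Lemma~\ref{lem:tour} to all active sets $U$ simultaneously.
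\begin{itemize}
\item If it returns a split, the pieces and $U\setminus P$ replace $U$ as active sets.
\item If it returns a certificate, we apply Lemma~\ref{lem:trim}. The set $A$ becomes a cluster, and $U\setminus A$ replaces $U$.
\end{itemize}
There are $\mathrm{poly}(n)$ calls, so all succeed with high probability. Every cluster is then a $\phi$-expander.

\paragraph{Runtime.} Each new active set has volume at most $(1-\widetilde\Omega(1))\deg(U)$. So there are at most $K=\Ot(1)$ phases, each with work $\Ot(m)$ and span $\Ot(1)$.

In the distributed model, each phase first refines every active set $U$ by applying Lemma~\ref{lem:ldd} to $G[U]$ with $r=\lceil K/\phi\rceil$. This provides the trees that our subroutines need. Each edge lies in $O(\log n)$ trees, so all parts can be processed together in $\Ot(1/\phi)$ rounds.

\paragraph{Error.} The low-diameter partitions cut at most $\phi m$ edges in total. Trimming cuts at most $\sum_A3\phi\deg(A)\le6\phi m$ edges. For the splits, consider the potential $\sum_v\deg(v)\log\deg(U_v)$, where $U_v$ is the active set or cluster containing $v$. It starts at $2m\log(2m)$, stays nonnegative and never increases. A $g$-split reduces it by at least $g\deg(P)$ and cuts $O(\phi\log\log n)\cdot g\deg(P)$ edges. The total error is therefore $O(\phi m\log n\log\log n)$.

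\subsection{The Clusters Are Flow Expanders}

Let $A\subseteq U$ be a cluster obtained by trimming, and assume \eqref{eq:conc}. For a pseudometric $\rho$ on $A$, define
\[
W=\sum_{e\in E[A]}\rho(e),\qquad a(v)=\sum_{u\in A}\frac{\deg(u)}{\deg(A)}\rho(u,v),\qquad\Sigma=\sum_{v\in A}\deg(v)a(v).
\]
By the duality for multicommodity flows \cite{LR99}, it suffices to show $\Sigma\le6W/\phi$.

We have $|a(u)-a(v)|\le\rho(u,v)\le a(u)+a(v)$. So we can extend $\rho$ to $U$ by treating $U\setminus A$ as one point at distance $a(v)$ from each $v\in A$. Put $a=0$ on $U\setminus A$. Counting only the pairs with $v\in A$ gives
\[
\sum_{u,v\in U}\frac{\mu(u)\mu(v)}M\rho(u,v)\ge(1-\eps)^2R\,\Sigma .
\]
We bound the left side from above by writing $\mu(u)\mu(v)/M=D(u,v)+D'(u,v)$.

Integrating \eqref{eq:trim} over the sets $\{v:a(v)>\theta\}$ gives $\Lambda\sum_{v\in A}|E(\{v\},U\setminus A)|\,a(v)\le2\Lambda W+\Sigma/2$. With Claim~\ref{clm:demand}, this shows $\sum D\rho\le R(\Lambda W+\Sigma/6)$.

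By Claim~\ref{clm:demand} and \eqref{eq:conc}, $D'$ is nonnegative, has marginals at most $\mu$, and has total mass at most $(8N+1)\eps M\le M/1000$. Let $\bar a=\Sigma/\deg(A)$, and let $a^*$ be a degree-weighted median of $a$ on $A$. Integrating the expansion of $G[A]$ over the level sets of $a$ gives
\[
\sum_{v\in A}\deg(v)(a(v)-\bar a)^+\le\sum_{v\in A}\deg(v)|a(v)-a^*|\le W/\phi .
\]
Using $\rho(u,v)\le a(u)+a(v)$ and $M\le2R\deg(A)$, we get
\[
\sum D'\rho\le\frac{2\bar aM}{1000}+2\sum_{v\in A}\mu(v)(a(v)-\bar a)^+\le\frac{R\,\Sigma}{250}+\frac{4RW}\phi .
\]
Altogether $\big((1-\eps)^2-\frac16-\frac1{250}\big)\Sigma\le\big(\frac16+4\big)W/\phi$. Hence $\Sigma\le6W/\phi$.\qed

\section{Lower Bounds}\label{sec:lower}

\subsection{Proof of Theorem~\ref{thm:rounds}}

Let $k=\sqrt n$. Give the vertices independent uniform identifiers from $\{1,\ldots,n^3\}$ and translation-invariant port numbers. The algorithm then succeeds with probability at least $1-2/n$. By translation invariance, each edge is marked with probability at most $6\kappa\phi$. Suppose that the algorithm takes $\ell-1$ rounds, where $\ell\le c'/(\kappa\phi)$ for a small constant $c'$.

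Consider an $s\times s$ array of $\ell\times\ell$ blocks, with $s=\lfloor k/(2\ell)\rfloor$. Call a block \emph{bad} if the $3\ell\times3\ell$ square centered on it contains at least $\ell$ marked edges. By Markov's inequality this has probability at most $p=108c'$. A good block is crossed by an unmarked row and an unmarked column that both span its square. For two good blocks sharing a side, the row of one meets the column of the other. So all these lines lie in one cluster.

Either the good blocks connect the left and right sides of the array, or there is a path of $s$ bad blocks, possibly with diagonal steps, that starts in the top row. Blocks at pairwise $\ell_\infty$-distance at least $5$ are independent. So the second event has probability at most $s8^sp^{s/81}\le1/2$ if $c'$ is small.

In the first event, some cluster contains two vertices at distance at least $k/4$. But a $\phi$-expander has diameter $O(\log n/\phi)$, which is less than $k/4$ if $C$ is large. This contradicts the success probability. Hence $\ell>c'/(\kappa\phi)$, and the theorem follows with $c=c'/2$.\qed

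\subsection{Proof of Theorem~\ref{thm:gap}}

We combine $k$ subdivided expanders of different scales so that every edge moves in all of them at once. Each edge then contributes to the cuts at every scale. But a path has only $O(1)$ choices per step, so it cannot steer in all $k$ of them at full speed.

\paragraph{The Construction.} Let $k$ be large and $T=4^k$. For $i=1,\ldots,k$ put $L_i=2^{k+i}$ and $t_i=T/L_i$. Obtain $X_i$ from a cubic $\Omega(1)$-expander on $2^{L_i}$ vertices by replacing each edge with a path of length $t_i$. Then $X_i$ has edge expansion $\Omega(1/t_i)$, and $\log|X_i|=\Theta(L_i)$. Let $P_i$ be the symmetric walk on $X_i$ that moves to each neighbor with probability $1/8$ and otherwise stays put. Let $P=P_1\otimes\cdots\otimes P_k$ be the walk on $X=X_1\times\cdots\times X_k$ that moves all coordinates independently.

Put $d=8^k$, and form the multigraph on $X$ with $dP(x,y)$ edges between distinct $x,y$. Each $x$ has $d$ \emph{slots}: one for each incident edge, and $dP(x,x)$ idle ones. Replace each $x$ by a \emph{cloud}, which is a copy of a fixed cubic $\Omega(1)$-expander on $d$ vertices. Assign the slots of $x$ to the vertices of its cloud by a uniformly random bijection, independently for each $x$. The resulting graph $G$ has degrees $3$ and $4$. Also $\log n=\Theta(T)$, so $k=\Theta(\log\log n)$.

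\begin{claim}
For every choice of the bijections, every nonempty $S$ with $|S|\le n/2$ has $\Omega(|S|\log(n/|S|)/T)$ leaving edges.
\end{claim}
\begin{proof}
Write $\partial S$ for the number of leaving edges. Let $S'$ be the union of the clouds that have more than half of their vertices in $S$. The clouds are expanders, so $|S\triangle S'|=O(\partial S)$, and hence $\partial S'=O(\partial S)$. If $|S\triangle S'|\ge|S|/2$, we are done.

Otherwise, view $S'$ as a subset of $X$ with density $p\in[|S|/(2n),3|S|/(2n)]$. In particular $p\le3/4$. Let $\beta=2\,\partial S'/n$. This is the probability that one step of $P$, from a uniform point, changes membership in $S'$. It suffices to show $\beta=\Omega(p\log(1/p)/T)$.

Fix $j$ and let $x$ be uniform. Obtain $x'$ from $x$ by moving only coordinate $j$, and obtain $y$ from $x$ by moving all other coordinates. Then $(x',y)$ is distributed as a step of $P$. The law of $(x,y)$ is at most twice that of a step of $P$, since $P_j$ stays put with probability at least $1/2$. So $x$ and $x'$ differ in membership with probability at most $3\beta$. By the expansion of $X_j$, resampling coordinate $j$ uniformly changes membership with probability $O(t_j\beta)$. Resampling all coordinates $j>i$ thus changes it with probability $O(t_{i+1}\beta)$.

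Choose the largest $i\ge0$ with $p\prod_{j\le i}|X_j|\le3/4$. Then $i<k$ and $\log(1/p)=O(L_{i+1})$. For any fixed values of the first $i$ coordinates, $S'$ has density at most $3/4$. So resampling the other coordinates changes membership with probability at least $p/4$. Hence $\beta=\Omega(p/t_{i+1})=\Omega(pL_{i+1}/T)=\Omega(p\log(1/p)/T)$.
\end{proof}

\begin{claim}
For some choice of the bijections, a $1-o(1)$ fraction of the pairs of vertices are at distance more than $\ell=\lfloor\sqrt k\,T/8\rfloor$.
\end{claim}
\begin{proof}
A ball of radius $T/2$ in $X_i$ contains an $O(2^{-L_i/2})$ fraction of $X_i$. So for a $1-o(1)$ fraction of the pairs $x,y\in X$, the distance between $x_i$ and $y_i$ is at least $T/2$ for every $i$. Fix such a pair. The Carne--Varopoulos bound \cite{Car85} states that a symmetric walk moves between two given points at distance $r$ in $j$ steps with probability at most $2e^{-r^2/(2j)}$. For $j\le\ell$ it gives
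\[
P^j(x,y)\le2^ke^{-kT^2/(8\ell)}\le2^ke^{-\sqrt kT}.
\]

Fix a start vertex in the cloud of $x$. A path of length at most $\ell$ is described by one of at most $2\cdot4^\ell$ words. Each letter names one of the three cloud edges, or says to cross the edge in the current slot. Follow a fixed word with $j$ crossings, and reveal the bijections only as needed. As long as the walk is a simple path, each crossing starts at a vertex whose slot is unrevealed. At most $2\ell\le d/2$ slots have been revealed. So a crossing from cloud $x'$ leads to cloud $x''$ with conditional probability at most $2P(x',x'')$.

The word therefore describes a simple path to the cloud of $y$ with probability at most $2^jP^j(x,y)$. Some such path exists with probability at most $2\cdot8^\ell\cdot2^ke^{-\sqrt kT}=o(1)$. Averaging over the pairs proves the claim.
\end{proof}

Since $\ell=\Theta(\log n\sqrt{\log\log n})$, the two claims prove Theorem~\ref{thm:gap}.\qed

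\section{Review of Algorithms for Expander Decompositions}\label{sec:review}

\paragraph{Sequential Algorithms.} Recursively removing sparse cuts goes back to \cite{KVV04}. Spielman and Teng \cite{ST04} gave a near-linear time algorithm whose clusters are only contained in expanders. Saranurak and Wang \cite{SW19} combined the cut-matching game \cite{KRV09} with trimming to get induced expanders with overhead $O(\log^3n)$ in time $\Ot(m/\phi)$. Fair cuts \cite{LNPS23} improved the time to $\Ot(m)$, and a spectral cut player \cite{ADK23} improved the overhead to $O(\log^2n)$. Vaughn \cite{Vau26} obtains both improvements together, and also handles weighted graphs. By rounding multicommodity flow programs, Bansal, Jambulapati and Saranurak \cite{BJS26} reached overhead $\log n\cdot\exp(O(\sqrt{\log\log n}))$ for flow expanders in polynomial time. Anand \cite{Ana26} improved this to $O(\log n\log\log n)$.

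\paragraph{Parallel and Distributed Algorithms.} Distributed expander decompositions were introduced in \cite{CPZ19} and improved in \cite{CS19,CS20}, with error polynomially larger than $\phi m$. The parallel push-relabel approach of \cite{CMPS25} brought the error down to $\Ot(\phi m)$. The parallel flow algorithm of \cite{AKL24} makes fair cuts available in polylogarithmic span, but it gives no \textsc{Congest} algorithm. To our knowledge, $\Ot(1/\phi^4)$ was the best previous round bound for polylogarithmic overhead.

\end{document}
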